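\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ph}[2]{{\left({#1}\right)}_{#2}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{One prime suffices for a formula of Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}

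\begin{abstract}
Ramanujan's series for $1/\pi$ have $p$-adic analogues, in which truncations of the series are $p$-adically small. We prove a converse. If a series of Ramanujan's shape with algebraic parameters behaves in this way at a single ordinary prime, then it comes from complex multiplication. It then behaves in the same way at every good prime and, when it converges, its sum is a nonzero algebraic multiple of $1/\pi$.
\end{abstract}

\maketitle

\section{Introduction}

The first of the seventeen series for $1/\pi$ in Ramanujan's paper \cite{R} of 1914 is
\begin{equation}\label{Ram}
\sum_{k=0}^{\infty}(6k+1)\frac{\ph{\frac12}{k}^3}{k!^3}\,\frac{1}{4^k}=\frac{4}{\pi},
\end{equation}
where $\ph{a}{k}=a(a+1)\dotsm(a+k-1)$. Van Hamme \cite{VH} found experimentally that for primes $p>3$,
\begin{equation}\label{J2}
\sum_{k=0}^{\frac{p-1}{2}}(6k+1)\frac{\ph{\frac12}{k}^3}{k!^3}\,\frac{1}{4^k}\equiv-\frac{p}{\Gamma_p\left(\frac12\right)^2}\pmod{p^4}.
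\end{equation}
This was one of thirteen such observations. McCarthy and Osburn \cite{MO} proved the one attached to Ramanujan's series for $2/\Gamma(\frac34)^4$, and suggested looking for a geometric source of the whole phenomenon.

Much has been done since. Long \cite{Lo} proved (\ref{J2}), and Van Hamme's list was completed in \cite{OZ}. Zudilin \cite{Z} conjectured a congruence modulo $p^3$ for general series of Ramanujan's type. Chisholm, Deines, Long, Nebe and Swisher \cite{CDLNS} derived such congruences modulo $p^2$ from complex multiplication. Versions for truncations at powers of $p$ were conjectured by Swisher \cite{Sw}, and several were proved by Guo and Zudilin \cite{GZ}.

These works start from a formula, or from complex multiplication, and arrive at congruences. We go in the other direction. Fix a rational number $s$ with $0<s<1$ and denominator $N$. Let $a$, $b$, $z$ be algebraic numbers with $(a,b)\neq(0,0)$ and $z\ne0,1$, and put
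\begin{equation*}
c_k:=\frac{\ph{\frac12}{k}\ph{s}{k}\ph{1-s}{k}}{k!^3},\qquad
F_n(z):=\sum_{k=0}^{n-1}c_kz^k,\qquad
S_n:=\sum_{k=0}^{n-1}(a+bk)c_kz^k.
\end{equation*}
Ramanujan's series have $N=2$, $3$, $4$ or $6$. We call a prime $v$ of $\Q(a,b,z)$ \emph{good} if $v\nmid 2N$ and $z$ is a unit at $v$.

\begin{question}\label{Quest}
Suppose that $S_{p^r}\to0$ as $r\to\infty$ at one good prime $v$ above $p$. Must there be a formula like (\ref{Ram}) behind this?
\end{question}

A proviso is needed, because at a supersingular prime the sums tend to $0$ for all $a$ and $b$. We therefore require that the unweighted sums do not tend to $0$, and this is what we mean by an \emph{ordinary} prime. In Section 2 we attach to $s$ and $z$ an abelian variety. For $s=\frac12$ it is the elliptic curve with $j$-invariant $64(4-z)^3/z^2$. We call $z$ \emph{singular} if this variety has complex multiplication. Our main result answers Question \ref{Quest} at ordinary primes.

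\begin{theorem}\label{Main}
Suppose that for one good prime $v$, above $p$, there are positive integers $n_i$ tending to $0$ in $\Z_p$ such that, $v$-adically,
\begin{equation}\label{Hyp}
S_{n_i}\to0\qquad\text{and}\qquad F_{n_i}(z)\not\to0.
\end{equation}
Then the following hold.
\begin{enumerate}
\item[(i)] The number $z$ is singular, $b\neq0$, and $a/b$ is determined by $s$ and $z$.
\item[(ii)] At every good prime, above $\ell$ say, $S_n\to0$ as $n\to0$ in $\Z_\ell$.
\item[(iii)] For every complex embedding with $|z|<1$ there is an algebraic number $\delta\ne0$ with
\begin{equation*}
\sum_{k=0}^{\infty}(a+bk)c_kz^k=\frac{\delta}{\pi}.
\end{equation*}
\end{enumerate}
Conversely, for each singular $z$ there are algebraic $a$ and $b\ne0$ for which \textup{(ii)} and \textup{(iii)} hold.
\end{theorem}

No rate of convergence is assumed in (\ref{Hyp}), and the sequence $n_i$ may be arbitrarily sparse. Away from singular values the theorem is a transcendence statement. For example, take $s=\frac12$ and $z=2$. Then $j=128$, so $z$ is not singular, and $F_{3^r}(2)$ is a $3$-adic unit by Lucas' theorem. Hence every $3$-adic limit point of the rational numbers
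\begin{equation*}
\sum_{k<3^r}\frac{k}{32^k}\binom{2k}{k}^3\bigg/\sum_{k<3^r}\frac{1}{32^k}\binom{2k}{k}^3
\end{equation*}
is transcendental.

Theorem \ref{Main} also shows that Ramanujan's four denominators are special on the $p$-adic side.

\begin{theorem}\label{Finite}
Fix $s$ with $N\notin\{2,3,4,6\}$. Then there are only finitely many pairs $(z,a/b)$ for which \textup{(\ref{Hyp})} holds at some good prime and along some sequence $n_i\to0$.
\end{theorem}

Section 2 collects what we need on hypergeometric curves, Frobenius structures and algebraic groups. Theorems \ref{Main} and \ref{Finite} are proved in Sections 3 and 4.

Several of the ideas are borrowed. The link between truncated series, bounded solutions and eigenvectors of Frobenius is due to Dwork \cite{D}. For elliptic curves, the eigenvector is the one which defines Katz's $p$-adic Eisenstein series of weight two \cite{K}. The transcendence input is Proposition \ref{Sub}, a crystalline counterpart of W\"ustholz's analytic subgroup theorem \cite{Wu}. We know no published reference for it, so we prove it in full. The auxiliary function is built by the box principle as in \cite{W}, and sections are counted along a subvariety as in \cite{H} and \cite{Bo}. Theorem \ref{Finite} follows the pattern of \cite{Wo} and \cite{CW}.

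The closest published converse results that we know are of two kinds. The criteria of the Chudnovskys \cite{CC} and Bost \cite{Bo} use congruences at infinitely many primes. Bertrand's theorem \cite{Ber} uses one prime, but a prime of multiplicative reduction, where the series converges. Independence theorems for complex periods and for $p$-adic $L$-values have very recently been announced (see the account in \cite{As}), and we do not use them.

Two cases remain outside our method. We prove no converse at non-ordinary primes, and none for Guillera's series for $1/\pi^2$.

\section{Preliminaries}

References for the classical facts below are \cite{AAR}, \cite{Ar} and \cite{Wo}. Let $f(x):={}_2F_1(s,1-s;1;x)$ and $\theta:=x\frac{d}{dx}$. The functions $f(x)$ and $f(1-x)$ solve
\begin{equation}\label{ODE}
\theta^2y=x(\theta+s)(\theta+1-s)y,
\end{equation}
and their Wronskian is
\begin{equation}\label{Wr}
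f(x)\frac{d}{dx}f(1-x)-f'(x)f(1-x)=-\frac{\sin\pi s}{\pi x(1-x)}.
\end{equation}
The local monodromies $T_0$ and $T_1$ of (\ref{ODE}) at $0$ and $1$ are unipotent and nontrivial, and $\tr(T_0T_1)=2\cos2\pi s$. Put
\begin{equation*}
Z:=4x(1-x),\qquad \vartheta:=Z\frac{d}{dZ}=\frac{x(1-x)}{1-2x}\,\frac{d}{dx}.
\end{equation*}
A quadratic transformation and Clausen's formula give
\begin{equation}\label{Clausen}
\sum_{k=0}^\infty c_kZ^k=f(x)^2\qquad\left(|Z|<1,\ \operatorname{Re}x<\tfrac12\right).
\end{equation}
More precisely, at any point $x\neq0,\frac12,1$ the solutions of
\begin{equation*}
\mathcal{D}:=\vartheta^3-Z\left(\vartheta+\tfrac12\right)(\vartheta+s)(\vartheta+1-s)
\end{equation*}
are the quadratic forms in a basis of solutions of (\ref{ODE}).

Write $s=m/N$. For $x\ne0,1$ let $C_x$ be the smooth projective model of
\begin{equation*}
w^N=u^m(1-u)^{N-m}(1-xu)^m.
\end{equation*}
The $N$-th roots of unity act on $w$. Let $J_x$ be the abelian subvariety of the Jacobian of $C_x$ on which they act through primitive characters. It has dimension $\phi(N)$, and $H_1(J_x,\Q)$ has dimension $2$ over $K:=\Q(\zeta_N)$.

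Let $H_x\subset H^1_{\mathrm{dR}}(J_x)$ be the eigenspace of $K$ which contains $\omega:=du/w$. Its holomorphic part is the line spanned by $\omega$. For the Gauss--Manin connection, $\omega$ satisfies (\ref{ODE}), and $\omega$ and its derivative $\omega'$ form a basis of $H_x$. Euler's integrals over $(0,1)$ and $(-\infty,0)$ give locally constant cycles $\gamma_0$, $\gamma_1\in H_1(J_x,\Q)$ and constants $\alpha_0$, $\alpha_1\in\Qb^{\times}$ with
\begin{equation}\label{Per}
\int_{\gamma_0}\omega=\alpha_0\pi f(x),\qquad\int_{\gamma_1}\omega=\alpha_1\pi f(1-x).
\end{equation}

Now let $x_0$ be a root of $4x(1-x)=z$. Write $J:=J_{x_0}$ and $H:=H_{x_0}$, and define
\begin{equation}\label{xi}
\xi:=a\,\omega+2b\,\frac{x_0(1-x_0)}{1-2x_0}\,\omega'\in H.
\end{equation}
The substitution $u\mapsto u/(u-1)$ identifies $C_x$ with $C_{1-x}$, and preserves $\omega$ and $\xi$ up to a constant factor. So the choice of $x_0$ is immaterial. The variety mentioned in the introduction is $J$.

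Let $E$ be the commutant of $K$ in $\operatorname{End}(J_{\Qb})\otimes\Q$. It is a semisimple subalgebra of $M_2(K)$. It acts on $H$, preserving the line of $\omega$, and only the elements of $K$ act as scalars. Thus if $E\ne K$, then $E$ acts diagonally and has exactly two stable lines in $H$. In this case $E$ is commutative of degree $2\dim J$, so $J$ has complex multiplication. Conversely, if $J$ has complex multiplication, then its Mumford--Tate group is a torus, and the commutant $E$ of this torus in $M_2(K)$ is larger than $K$. Hence
\begin{equation*}
z\text{ is singular}\iff E\neq K.
\end{equation*}

We turn to the $p$-adic theory. Let $L$ be a number field and $v$ a prime of $L$ above $p$. Let $\cO$ be the ring of integers of $L_v$, with uniformizer $\varpi$ and residue field $\mathbb{F}_q$. If an abelian variety $A$ over $L$ has good reduction $A_0$ at $v$, then
\begin{equation*}
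H^1_{\mathrm{dR}}(A/L)\otimes L_v=H^1_{\mathrm{rig}}(A_0/L_v),
\end{equation*}
and the right side is functorial in $A_0$. In particular, the $q$-power Frobenius of $A_0$ gives a linear automorphism $\Fr$ of this space, whose eigenvalues are algebraic. For a closed subvariety $\Gamma\subset A_0$, the \emph{tube} $]\Gamma[$ is the open subset of the rigid space $A^{\mathrm{an}}$ consisting of the points which reduce into $\Gamma$. The rigid cohomology of $\Gamma$ is the de Rham cohomology of $]\Gamma[$, and restriction from $A_0$ to $\Gamma$ is restriction to the tube \cite{Be}.

Suppose that $L$ contains $\zeta_N$, $a$, $b$ and $x_0$, and that $v$ lies above a good prime. Then $x_0$ and $1-x_0$ are units, and $c_k\in\Z_p$ for all $k$. Put $t:=x-x_0$ and $\cR:=\cO[[t]][1/p]$. We call the elements of $\cR$ \emph{bounded}. The curves $C_x$ form a smooth projective family over $\cO[x,1/(x(1-x))]$, so their cohomology is a convergent $F$-isocrystal \cite{Be}, \cite{O}. This has two consequences.
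\begin{enumerate}
\item[(F1)] Every solution of (\ref{ODE}) in $L_v[[t]]$ converges for $|t|<1$.
\item[(F2)] Let $\cH$ be the $\cR$-dual of $\cR\omega\oplus\cR\omega'$. There is an additive map $\Psi$ of $\cH\otimes_{\cR}L_v[[t]]$ to itself, semilinear for $g(t)\mapsto g(t^q)$, which preserves $\cH$ and preserves the horizontal sections. At $t=0$ it is the inverse transpose of $\Fr$ on $H\otimes L_v$.
\end{enumerate}
The horizontal sections correspond to the solutions $y$ of (\ref{ODE}), through
\begin{equation*}
\lambda_y(\omega)=y,\qquad\lambda_y(\omega')=y'.
\end{equation*}
We have $\lambda_y\in\cH$ if and only if $y$ is bounded. We write $\lambda_y^0$ for the value of $\lambda_y$ at $t=0$, which is a linear form on $H\otimes L_v$.

Finally, we need two facts about algebraic groups. On a smooth variety or smooth rigid space, $H^1_{\mathrm{dR}}$ classifies $\Ga$-torsors with an integrable connection. On an abelian variety $A$, the torsor attached to a class $\eta$ is a commutative extension
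\begin{equation}\label{Ext}
0\to\Ga\to G\to A\to0,
\end{equation}
and the connection is an invariant $1$-form $\tilde\eta$ on $G$ which is nonzero on $\Ga$ (see Chapter I of \cite{MM}). The second fact is the one-point case of Philippon's zero estimate, Th\'eor\`eme 2.1 of \cite{P}.

\begin{theorem}\label{Zero}
Let $G$ be a connected commutative algebraic group over $\mathbb{C}$, embedded as a locally closed subvariety of a projective space, and let $W$ be a subspace of $\Lie G$. There is a constant $C$ with the following property. Let $D$ and $U$ be positive integers. Suppose that a form of degree $D$, not identically zero on $G$, vanishes at the origin to order greater than $U\dim G$ along $W$. Then there is a connected algebraic subgroup $G'\neq G$ with
\begin{equation*}
U^{\dim W/(W\cap\Lie G')}\le C\,D^{\dim G/G'}.
\end{equation*}
\end{theorem}

\section{Proof of Theorem \ref{Main}}

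\noindent\emph{Proof of Theorem \ref{Main}.} The theorem will follow once we show that (\ref{Hyp}) implies
\begin{equation}\label{CM}
E\ne K,\qquad b\neq0,\qquad\text{the line spanned by $\xi$ is $E$-stable},
\end{equation}
and that (\ref{CM}) implies (ii) and (iii). Indeed, for singular $z$ there is exactly one $E$-stable line other than that of $\omega$, and it is defined over $\Qb$. This gives both (i) and the converse statement. We begin with two lemmas which hold at every good prime.

\begin{lemma}\label{Bounded}
The bounded solutions of \textup{(\ref{ODE})} form a space of dimension at most one. If $y$ is a nonzero bounded solution, then $\ker\lambda_y^0$ is stable under $\Fr$, and $\Fr$ is not a scalar on $H\otimes L_v$.
\end{lemma}

\begin{proof}
Let $Y$ be the matrix with rows $(y_1,y_2)$ and $(\theta y_1,\theta y_2)$, where $y_1$, $y_2$ is a basis of solutions. Then
\begin{equation*}
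\theta Y=MY,\qquad M=\begin{pmatrix}0&1\\ \frac{s(1-s)x}{1-x}&\frac{x}{1-x}\end{pmatrix},
\end{equation*}
and $\det Y$ is a constant multiple of $1/(1-x)$, hence a unit of $\cR$. The matrices $M_k:=x^kY^{(k)}Y^{-1}/k!$ satisfy $M_0=1$ and
\begin{equation*}
(k+1)M_{k+1}=\theta M_k+M_k(M-k).
\end{equation*}
So their entries lie in $\Q[x,1/(1-x)]$, and for $k\ge1$,
\begin{equation}\label{Mk}
M_k(0)=\frac{(-1)^{k-1}}{k}\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\end{equation}
Suppose that $Y$ is bounded. Then the Taylor coefficients of $M_k$ at $x_0$ are bounded independently of $k$. For a function $P(x)/(1-x)^j$, the largest absolute value of a Taylor coefficient is the Gauss norm of $P$, whether we expand at $x_0$ or at $0$. Thus $M_k(0)$ is bounded independently of $k$, contrary to (\ref{Mk}). This proves the first assertion.

Let $y\neq0$ be bounded. By (F2), $\Psi\lambda_y$ is a bounded horizontal section, and so is a constant multiple of $\lambda_y$. Setting $t=0$ shows that $\ker\lambda_y^0$ is stable under $\Fr$.

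Now suppose that $\Fr$ is a scalar, so that $\Psi$ acts on the horizontal sections by a constant $\kappa\ne0$. The series $y$ and $y'$ have no common zero in $|t|<1$, so by Weierstrass preparation they generate the unit ideal of $\cR$. Let $y_2$ be any solution. The Wronskian of $y$ and $y_2$ is bounded, so there is $e\in\cH$ with $\lambda_y\wedge e=\lambda_y\wedge\lambda_{y_2}$. Hence
\begin{equation*}
\lambda_{y_2}=e+g\lambda_y
\end{equation*}
for some $g\in L_v[[t]]$. Applying $\Psi$ gives
\begin{equation*}
\bigl(g(t)-g(t^q)\bigr)\lambda_y=\kappa^{-1}\Psi e-e\in\cH.
\end{equation*}
Therefore $h(t):=g(t)-g(t^q)$ is bounded. As $h(0)=0$, the series
\begin{equation*}
g=g(0)+\sum_{j\ge0}h\bigl(t^{q^j}\bigr)
\end{equation*}
is also bounded. So every solution $y_2$ is bounded, which we have excluded.
\end{proof}

\begin{lemma}\label{Limit}
Let $n_i$ be positive integers tending to $0$ in $\Z_p$. There are $\kappa\in L_v$ and a bounded solution $y$ of \textup{(\ref{ODE})}, possibly zero, such that along a subsequence
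\begin{equation*}
F_{n_i}(z)\to\kappa\,\lambda_y^0(\omega)^2\qquad\text{and}\qquad S_{n_i}\to\kappa\,\lambda_y^0(\omega)\,\lambda_y^0(\xi).
\end{equation*}
\end{lemma}

\begin{proof}
The polynomials $F_n(Z)$ lie in $\cO[[t]]$, which is compact for coefficientwise convergence. Pass to a subsequence along which they converge to $V\in\cO[[t]]$. The recurrence for $c_k$ gives
\begin{equation*}
\mathcal{D}F_n(Z)=-n^3c_nZ^n,
\end{equation*}
and so $\mathcal{D}V=0$.

If $V=0$, take $y=0$. Otherwise $V=y_1y_2$ for two nonzero solutions of (\ref{ODE}) over a finite extension of $L_v$. By (F1), their Gauss norms of radius $r<1$ are finite. These norms are multiplicative and nondecreasing in $r$, and those of $V$ are at most $1$. So $y_1$ and $y_2$ both have bounded coefficients. The formation of the space of bounded solutions commutes with finite extensions of $L_v$, so Lemma \ref{Bounded} gives $V=\kappa y^2$ with $y\in\cR$.

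The two limits are the values at $t=0$ of $V=\kappa y^2$ and of
\begin{equation*}
aV+b\,\vartheta V=\kappa y\,(ay+2b\,\vartheta y).
\end{equation*}
The lemma now follows from (\ref{xi}).
\end{proof}

\begin{lemma}\label{Formula}
Condition \textup{(\ref{CM})} implies \textup{(ii)} and \textup{(iii)}.
\end{lemma}

\begin{proof}
Enlarge $L$ so that $E$ is defined over $L$, and take any good prime. Then $\Fr$ commutes with $E$. If $y$ is a nonzero bounded solution, then $\ker\lambda_y^0$ is a full eigenspace of $\Fr$ by Lemma \ref{Bounded}. It is therefore $E$-stable, and so is spanned by $\omega$ or by $\xi$. In both cases $\lambda_y^0(\omega)\lambda_y^0(\xi)=0$. By Lemma \ref{Limit}, every sequence $n_i\to0$ has a subsequence along which $S_{n_i}\to0$. This proves (ii).

For (iii), choose the root $x_0$ with $\operatorname{Re}x_0<\frac12$. By (\ref{Clausen}), (\ref{Per}) and (\ref{xi}),
\begin{equation}\label{Prod}
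\alpha_0^2\pi^2\sum_{k=0}^\infty(a+bk)c_kz^k=\int_{\gamma_0}\omega\int_{\gamma_0}\xi.
\end{equation}
By (\ref{Wr}) and $b\ne0$, the periods of $\omega$, $\xi$ over $\gamma_0$, $\gamma_1$ have determinant in $\Qb^\times\pi$. In particular $\gamma_0$, $\gamma_1$ is a basis of $H_1(J,\Q)\otimes_K\Qb$. This space also has a basis $e_1$, $e_2$ of eigenvectors of $E$, and by (\ref{CM}) we can number them so that $\int_{e_1}\xi=\int_{e_2}\omega=0$. Changing basis in the determinant, we get
\begin{equation*}
\int_{e_1}\omega\int_{e_2}\xi\in\Qb^\times\pi.
\end{equation*}
Write $\gamma_0=\beta_1e_1+\beta_2e_2$ with $\beta_1$, $\beta_2\in\Qb$. The right side of (\ref{Prod}) then lies in $\beta_1\beta_2\Qb^\times\pi$.

It remains to check that $\beta_1\beta_2\ne0$. If not, $\gamma_0$ is an eigenvector of $E$. Then $K\gamma_0$ is the kernel of an element of $E$, so it is the homology of a nonzero abelian subvariety of $J$. On the other hand, $f$ is holomorphic at $0$, so $K\gamma_0$ is both the kernel and the image of $T_0-1$. This kernel and image are orthogonal for the polarization. Thus the polarization vanishes on a nonzero abelian subvariety, which is impossible.
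\end{proof}

We now deduce (\ref{CM}) from (\ref{Hyp}). Pass to a subsequence on which $F_{n_i}(z)$ stays away from $0$, and apply Lemma \ref{Limit}. We obtain a bounded solution $y$ with $\lambda_y^0(\omega)\ne0$ and $\lambda_y^0(\xi)=0$. As $\xi\neq0$, it follows that $b\neq0$. By Lemma \ref{Bounded}, $\Fr$ is not a scalar on $H\otimes L_v$, and
\begin{equation*}
\Fr\xi=\nu\xi
\end{equation*}
for an algebraic number $\nu\in L_v$. We adjoin $\nu$ to $L$, which does not change $L_v$. On $A:=J\times J$, the class
\begin{equation*}
\eta:=\mathrm{pr}_2^*\xi-\nu\,\mathrm{pr}_1^*\xi\in H^1_{\mathrm{dR}}(A/L)
\end{equation*}
vanishes on the graph $\Gamma\subset A_0$ of Frobenius.

If a class vanishes on two abelian subvarieties, then it vanishes on their sum. So there is a largest abelian subvariety $B\subset A$ on which $\eta$ vanishes, and $B$ is defined over $L$. It is stable under the diagonal action of $\zeta_N$, because $\eta$ is an eigenvector for this action. We claim that
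\begin{equation}\label{Claim}
\text{$\Gamma$ maps to zero in the reduction of $A/B$.}
\end{equation}

Grant this, and let $B'$ be the identity component of $B\cap(0\times J)$, viewed inside $J$. Since $\xi$ vanishes on $B'$, we have $B'\neq J$. There are two cases.

If $B'\ne0$, Poincar\'e reducibility gives an idempotent $\epsilon\in E\setminus K$ with image $B'$, and $\epsilon^*\xi=0$.

If $B'=0$, then $\mathrm{pr}_1\colon B\to J$ is an isogeny, because (\ref{Claim}) forces $\dim B\ge\dim J$. So $B$ is the graph of some $\epsilon\in E$, and $\epsilon^*\xi=\nu\xi$. A multiple of $\mathrm{pr}_2-\epsilon\circ\mathrm{pr}_1$ factors through $A/B$. By (\ref{Claim}), $\epsilon$ therefore reduces to Frobenius. As $\Fr$ is not a scalar, $\epsilon\notin K$.

In both cases $\xi$ is an eigenvector of an element of $E\setminus K$. The eigenlines of such an element are the two $E$-stable lines, so (\ref{CM}) holds. All that is left is (\ref{Claim}), which is a case of the following.

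\begin{prop}\label{Sub}
Let $A$ be an abelian variety over a number field $L$, with good reduction $A_0$ at a prime $v$. Let $\eta\in H^1_{\mathrm{dR}}(A/L)$, and let $B$ be the largest abelian subvariety of $A$ on which $\eta$ vanishes. If $\Gamma$ is an abelian subvariety of $A_0$ and $\eta$ restricts to zero in $H^1_{\mathrm{rig}}(\Gamma/L_v)$, then $\Gamma$ maps to zero in the reduction of $A/B$.
\end{prop}

\begin{proof}
The class $\eta$ comes from $A/B$, and a surjection of abelian varieties is injective on $H^1$. We may therefore replace $A$ by $A/B$ and $\Gamma$ by its image. So assume that $\eta$ vanishes on no nonzero abelian subvariety of $A$. Put
\begin{equation*}
g:=\dim A,\qquad d:=\dim\Gamma,\qquad c:=g-d,
\end{equation*}
and suppose for a contradiction that $d\ge1$. Let $D$ be a large integer and put
\begin{equation*}
T:=D^{1+1/g}.
\end{equation*}
The constants $C_1,C_2,\dotsc$ below are positive and independent of $D$.

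\medskip
\noindent\emph{Step 1: a lower bound.} Let $G$ and $\tilde\eta$ be as in (\ref{Ext}). Let $W:=\ker\tilde\eta\subset\Lie G$, with a basis $\partial_1,\dotsc,\partial_g$ of invariant derivations defined over $L$. As $G\to A$ is affine, there is an ample line bundle $\cL$ on $A$ whose pullback has sections $X_0,\dotsc,X_r$ embedding $G$ in $\mathbb{P}^r$. We may assume that $X_0(0)\neq0$. For a form $P$ of degree $D$ and a multi-index $\tau$, put
\begin{equation*}
P_\tau:=\partial^\tau\bigl(P/X_0^D\bigr)(0).
\end{equation*}

Let $G'\ne G$ be a connected algebraic subgroup. If $\Lie G'\subset W$, then $G'$ meets $\Ga$ trivially. It is then a horizontal section over an abelian subvariety of $A$. The class $\eta$ vanishes on this subvariety, so $G'=0$, and the inequality in Theorem \ref{Zero} reads $U^g\le CD^{g+1}$. If $\Lie G'\not\subset W$, the two exponents in that inequality are equal, and it gives $U=O(D)$. In either case $U=O(T)$. So if $P$ does not vanish identically on $G$, then $P_\tau\neq0$ for some $\tau$ with $|\tau|\le C_1T$.

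Suppose in addition that the coefficients of $P$ are integers of absolute value at most $e^T$. Choose generators, including the $X_i/X_0$, for the coordinate ring of an affine neighbourhood of $0$. Each $\partial_j$ sends each generator to a fixed polynomial in the generators. One differentiation therefore raises the degree by $O(1)$ and multiplies the denominator by a fixed integer. At each archimedean place, it multiplies the sum of the absolute values of the coefficients by $O(T)$. Hence $P_\tau\in L$ has logarithmic height $O(T\log T)$, and Liouville's inequality gives
\begin{equation}\label{Lower}
\max_{|\tau|\le C_1T}|P_\tau|_v\ge\exp(-C_2T\log T).
\end{equation}

\medskip
\noindent\emph{Step 2: counting sections on the tube.} Let $\cA$ be the abelian scheme over $\cO$ which extends $A$, and extend $\cL$ to a line bundle on $\cA$. The ideal $\cI$ of $\Gamma$ in $\cA$ is locally generated by a regular sequence $\varpi,t_1,\dotsc,t_c$. Adjoin to $\cO$ a square root $\rho$ of $\varpi$. Let $\cX$ be the scheme, affine over $\cA\otimes\cO[\rho]$, obtained by adjoining $\rho^{-1}\cI$ to the structure sheaf. Over an affine open set $\operatorname{Spec}R$ it is the spectrum of
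\begin{equation*}
R[\rho][u_1,\dotsc,u_c]\big/(\rho u_1-t_1,\dotsc,\rho u_c-t_c).
\end{equation*}
The generic fibre of its $\rho$-adic completion $\widehat{\cX}$ is the quasi-compact subset of $]\Gamma[$ on which all $|t_j|\le|\rho|$.

The ideal $\cJ:=\rho^{-1}\cI\cO_{\cX}$ is locally generated by the regular sequence $\rho,u_1,\dotsc,u_c$. So $\cO_{\cX}/\cJ=\cO_\Gamma$, and division by $\rho$ identifies $\cI/\cI^2$ with $\cJ/\cJ^2$. Consequently
\begin{equation*}
\cJ^j/\cJ^{j+1}\cong\operatorname{Sym}^j(\cI/\cI^2).
\end{equation*}
The bundle $\cI/\cI^2$ is an extension of the conormal bundle of $\Gamma$ in $A_0$ by $\cO_\Gamma$. This conormal bundle is trivial, since $\Gamma$ is a subgroup of $A_0$. Therefore, for $\mu\ge1$, the sheaf $\cO_{\cX}/\cJ^\mu$ has a filtration with $\binom{\mu+c}{c+1}\le\mu^{c+1}$ quotients, each isomorphic to $\cO_\Gamma$. Since $\dim H^0(\Gamma,\cL^D)=O(D^d)$, we obtain
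\begin{equation}\label{Count}
\#H^0\bigl(\widehat{\cX},\cL^D/\cJ^\mu\cL^D\bigr)\le\exp\bigl(C_3D^d\mu^{c+1}\bigr).
\end{equation}

\medskip
\noindent\emph{Step 3: the auxiliary form.} By hypothesis, $\eta$ is zero in the de Rham cohomology of $]\Gamma[$. So the torsor $G$ has an analytic section $\sigma$ over the whole tube with $\sigma^*\tilde\eta=0$. After adding a constant, $\sigma(0)=0$. The $\sigma^*X_i$ are analytic sections of $\cL$ on $]\Gamma[$. By quasi-compactness, there is an integer $l\ge0$ such that every $p^l\sigma^*X_i$ is a section of $\cL$ on $\widehat{\cX}$. Hence $P\mapsto p^{lD}\sigma^*P$ defines an additive map from the integral forms of degree $D$ to the group in (\ref{Count}).

Put
\begin{equation*}
\beta:=\frac{d}{g(c+1)}>0,\qquad\mu:=\lfloor\varepsilon TD^\beta\rfloor,
\end{equation*}
where $\varepsilon>0$ is fixed and satisfies $C_3\varepsilon^{c+1}<1/(g+1)!$. Then
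\begin{equation*}
D^d\mu^{c+1}\le\varepsilon^{c+1}D^{d+d/g}\,T^{c+1}=\varepsilon^{c+1}T^{g+1}.
\end{equation*}
As $\dim G=g+1$, there are at least $D^{g+1}/(g+1)!=T^g/(g+1)!$ monomials of degree $D$ which are linearly independent on $G$. They have at least $\exp\bigl(T^{g+1}/(g+1)!\bigr)$ linear combinations with integer coefficients in $[0,e^T]$. This exceeds the bound (\ref{Count}), so two of these combinations have the same image. Their difference $P$ is not identically zero on $G$, has integer coefficients of absolute value at most $e^T$, and satisfies
\begin{equation}\label{Small}
p^{lD}\sigma^*P\in H^0\bigl(\widehat{\cX},\cJ^\mu\cL^D\bigr).
\end{equation}

\medskip
\noindent\emph{Step 4: an upper bound.} Consider the $v$-adic exponential map
\begin{equation*}
\mathbf{e}(w):=\exp_G(w_1\partial_1+\dotsb+w_g\partial_g).
\end{equation*}
The origin is an $\cO$-point of $\cA$ which reduces into $\Gamma$, so $|t_j(0)|\le|\varpi|$ for all $j$. We can thus fix a small closed polydisc $\Delta$ about $0$, independent of $D$, with three properties. The map $\mathbf{e}$ converges on $\Delta$. Its projection to $A$ stays in the residue disc of the origin and satisfies $|t_j|\le|\varpi|$. Finally, $X_0\circ\mathbf{e}$ has constant absolute value with respect to a local generator of $\cL$.

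Both $\mathbf{e}$ and $\sigma$ pull $\tilde\eta$ back to zero and pass through the origin. So $\mathbf{e}(\Delta)$ lies in the image of $\sigma$. On the projection of $\mathbf{e}(\Delta)$ we have $|u_j|\le|\varpi/\rho|=|\rho|$, so every local section of $\cJ$ has absolute value at most $|\rho|$ there. By (\ref{Small}),
\begin{equation*}
\bigl|(P/X_0^D)(\mathbf{e}(w))\bigr|\le C_4^D\,|\rho|^\mu\qquad(w\in\Delta).
\end{equation*}
The Taylor coefficients of this function are the numbers $P_\tau/\tau!$. Cauchy's inequality now yields
\begin{equation}\label{Upper}
\max_{|\tau|\le C_1T}|P_\tau|_v\le\exp\bigl(C_5T-C_6TD^\beta\bigr).
\end{equation}
Since $\beta>0$ and $\log T\le2\log D$, the bounds (\ref{Lower}) and (\ref{Upper}) are incompatible for large $D$. Hence $d=0$. This proves the proposition, and with it Theorem \ref{Main}.
\end{proof}

\section{Proof of Theorem \ref{Finite}}

\begin{proof}[Proof of Theorem \ref{Finite}]
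By part (i) of Theorem \ref{Main}, it is enough to show that $\cos2\pi s\in\Q$ whenever there are infinitely many singular values $z$.

After a finite \'etale base change and an isogeny, the family $J_x$ defines a map to the moduli space of principally polarized abelian varieties. This map is not constant, as the monodromy is infinite. The Andr\'e--Oort theorem for this moduli space \cite{T} says that an irreducible closed curve containing infinitely many points with complex multiplication is a Shimura curve. So if there are infinitely many singular values, the generic Mumford--Tate group $\mathbf{M}$ of the family has a Hermitian symmetric domain of dimension one. Thus $\mathbf{M}^{\mathrm{ad}}$ is $\Q$-simple, and its only noncompact real factor is $\mathrm{PGL}_2$.

A subgroup of finite index in the monodromy group lies in $\mathbf{M}(\Q)$. So $T_0^n$ and $T_1^n$ lie in $\mathbf{M}(\Q)$ for all multiples $n$ of some positive integer. In particular, $\mathbf{M}^{\mathrm{ad}}$ has a nontrivial rational unipotent element. It therefore has no compact real factor, and so has dimension three.

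It follows that $\mathbf{M}$ acts on the traceless endomorphisms of $H_x$ by the adjoint representation of $\mathbf{M}^{\mathrm{ad}}$, which is defined over $\Q$. Hence $(\tr\gamma)^2/\det\gamma\in\Q$ for all $\gamma\in\mathbf{M}(\Q)$, where the trace and determinant are taken on $H_x$. Put $\tau:=2\cos2\pi s-2$. As $T_0$ and $T_1$ are unipotent,
\begin{equation*}
\tr(T_0^nT_1^n)=2+n^2\tau,\qquad\det(T_0^nT_1^n)=1.
\end{equation*}
So $4\tau+n^2\tau^2$ is rational for infinitely many $n$. This forces $\tau\in\Q$, and therefore $N\in\{2,3,4,6\}$.
\end{proof}

\end{document}
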